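\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PO}{\operatorname{PO}}
\newcommand{\Mat}{\operatorname{Mat}}
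\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\fin}{\mathrm{fin}}

\title{The sup-norm problem for newforms of powerful level on division algebras of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For newforms on $\GL(2)$ of powerful level, the trivial bound for the sup-norm can be improved twice: first by local representation theory, and then by amplification. We carry out both steps in higher rank, for the compact quotients attached to a division algebra of any degree $n\geq 3$ over $\Q$. An $L^2$-normalised newform $\varphi$ of level $N=p^c$ is shown to satisfy
$\|\varphi\|_\infty\ll_p N^{\frac{2n-3}{4}-\frac{n-2}{8n}+\eps}$,
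where $\frac{n-1}{2}$ is the trivial exponent and $\frac{2n-3}{4}$ is the local one. The local bound is new as well, and it also holds on compact sets for the split group. For arbitrary levels we improve on the local bound by at least $N^{1/80-\eps}$, whatever the degree.
\end{abstract}

\tableofcontents

\section{Introduction}

How large a newform can be at a single point depends on two things. The first is local: it is the size of the smallest family in which the form can be placed using only its behaviour at the ramified primes. The second is global: Hecke operators spread a large value over many other points, and this competes with the $L^2$-normalisation.

For $\GL(2)$, both mechanisms are well developed. In higher rank and at levels divisible by high prime powers, the first one has been missing. The balanced newvector of $\GL(2)$ is controlled through explicit models and stationary phase, and a case-by-case analysis of this kind is not practical for $\GL(n)$.

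In this paper we find a local bound for newforms of every level and degree, and we go beyond it on compact quotients. The only property of the local representation that we use is that its newvector is unique. In particular, its type plays no role, and neither do the residue characteristic or the Ramanujan conjecture.

Section~\ref{sec:sketch} outlines the argument. Section~\ref{sec:local} is purely local and contains the two estimates on which everything rests. After fixing the adelic notation in Section~\ref{sec:global}, we deduce the local bound in Section~\ref{sec:pre1}. Section~\ref{sec:amp} supplies an amplifier and the matching counting results, and Section~\ref{sec:pre2} completes the proofs.

\subsection{The main theorem}

Let $n\geq3$ and let $D$ be a central division algebra of degree $n$ over $\Q$ that splits over $\R$. Fix a maximal order $\Oc$, together with isomorphisms $\Oc_p\cong\Mat_n(\Z_p)$ at the primes where $D$ splits. For an integer $N$ composed of such primes, let $\Oc_0(N)\subseteq\Oc$ be the order of elements whose last row is congruent to $(0,\dots,0,*)$ modulo $N$. The quotient
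\[
\mathbb{X}_N=\Oc_0(N)^\times\backslash\PGL_n(\R)/\PO(n)
\]
is compact, of volume $N^{n-1+o(1)}$. We define $\|\cdot\|_2$ using the invariant \emph{probability} measure on $\mathbb{X}_N$. The trivial bound for a Laplace eigenfunction of bounded eigenvalue is then $\|\varphi\|_\infty\ll N^{(n-1)/2+\eps}\|\varphi\|_2$.

By a \emph{Hecke--Maaß newform of level $N$} we mean a function on $\mathbb{X}_N$ whose adelic lift generates an irreducible automorphic representation $\pi$ with the following property: for every $p\mid N$, the vectors of $\pi_p$ fixed by $\Oc_0(N)_p^\times$ form a line. By the theory of Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS,Jac}, this condition holds when $\pi_p$ is generic of conductor $p^{\ord_p N}$. All implied constants may depend on $D$, on $\eps$, and on an upper bound for the Laplace eigenvalue.

\begin{theorem}\label{th:depth}
Let $p$ be a prime at which $D$ splits, and let $\varphi$ be a Hecke--Maaß newform of level $N=p^c$. Then
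\[
\|\varphi\|_\infty\ll_p N^{\frac{2n-3}{4}-\frac{n-2}{8n}+\eps}\,\|\varphi\|_2 .
\]
\end{theorem}

For $n=3$, for instance, the trivial exponent is $1$, the local exponent is $3/4$, and the theorem gives $17/24$. A smaller saving holds uniformly in all levels. Throughout, $N_0$ denotes the largest integer with $N_0^2\mid N$.

\begin{theorem}\label{th:general}
Let $\varphi$ be a Hecke--Maaß newform of level $N$, and put $\delta_n=\frac{2n-5}{16(2n-1)}\geq\frac1{80}$. Then
\[
\|\varphi\|_\infty\ll\Big(\frac{N^{n-1}}{N_0}\Big)^{1/2}N^{-\delta_n+\eps}\,\|\varphi\|_2 .
\]
\end{theorem}

We refer to $(N^{n-1}/N_0)^{1/2}$ as the \emph{local bound}. Theorem~\ref{th:local} establishes it on compact sets for a suitable translate of $\varphi$, also when $D=\Mat_n(\Q)$. The further savings in Theorems~\ref{th:depth} and~\ref{th:general} need $D$ to be a division algebra, and we do not prove them for the matrix algebra. We also make no claim in the spectral aspect.

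\subsection{A short history of the level aspect}

We list the results closest to ours, all converted to our normalisation. Nearly all of them rest on the amplification method, brought to the subject by Iwaniec and Sarnak \cite{IS} in the spectral aspect and extended to $\PGL(n)$ by Blomer and Maga \cite{BM}.

For $n=2$ there are two regimes.
\begin{itemize}
\item \textbf{Squarefree levels.} The trivial exponent $1/2$ was first lowered by Blomer and Holowinsky \cite{BH} and, on compact quotients, by Templier \cite{Tem}. Harcos and Templier \cite{HT} reached $1/3$, and Khayutin, Nelson and Steiner \cite{KNS} reached $1/4$ using theta functions.
\item \textbf{Powerful levels.} Marshall \cite{Mar} discovered the local bound $(N/N_0)^{1/2}$; see also Saha \cite{Sah}. For $N=p^c$ this is the exponent $1/4$. It was improved to $5/24$ by Hu and Saha \cite{HS} on compact quotients, and by Assing and Toma \cite{AT} for $\Gamma_0(p^c)$ with $p$ odd and $4\mid c$.
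\end{itemize}

Much less is known for $n\geq3$. Hu \cite{Hu} treats the depth aspect for forms corresponding to minimal vectors, which are not newforms. For the split group and prime $N$, Toma \cite{Tom2} saves $N^{1/(4n^2)}$ over the trivial bound in the bulk of the space when $n$ is prime, and he obtains a result for all $n$ under the Riemann hypothesis.

The result directly comparable with ours is \cite[Theorem~3]{Tom1}. For odd $n$ it bounds Hecke--Maaß forms on $\mathbb{X}_N$ by
\[
N^{\frac{n-1}{2}-\frac1{4n^3}+\eps},
\]
with a simultaneous saving in the eigenvalue. For newforms, Theorem~\ref{th:general} is stronger in the level aspect for every $N$ and every $n$. In the depth aspect, the saving over the trivial exponent grows from $\frac1{4n^3}$ to $\frac38-\frac1{4n}$. As far as we know, neither the local bound nor an improvement of it was previously available for newforms of powerful level in any degree $n\geq 3$.

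\section{Sketch of the proof}\label{sec:sketch}

This section is informal and is not used later. We take $N=T^2$ with $T=p^m$, and we ignore powers of $p$ and of $\log N$.

\subsection{The balanced newvector}

In its usual position, the newvector generates a representation of $J=\GL_n(\Z_p)$ of dimension about $N^{n-1}$ (see \cite{Hum}), and nothing is gained. Following Marshall \cite{Mar}, we translate it so that it is fixed by the group $H$ of matrices that are block diagonal of shape $(n-1,1)$ modulo $T$.

The quotient $H\backslash J$ has $T^{2n-2}$ points. It consists of pairs of a line and a complementary hyperplane modulo $T$, and it behaves like a complex projective space of real dimension $2n-2$ at frequency $T$. This suggests that the translated newvector generates a representation of dimension at most $T^{2n-3}$. To prove it, we apply a Fourier transform to the covector defining one member of the pair. The pair turns into two vectors of the same kind, and a hidden action of $\GL_2(\Z/T\Z)$ appears. The irreducible representations of this group have dimension at most about $T$, and the bound follows.

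\subsection{The baseline bound and decay}

Let $f$ be the matrix coefficient of the translated newvector, restricted to $J$ and scaled to be an idempotent. Its size at the identity is at most $T^{2n-3}$, and the pretrace inequality turns this into the local bound.

The function $f$ is constant on double cosets of $H$, and we know its $L^2$-norm. Hence $f(g)$ is small whenever $HgH$ is large. If $Q$ is the product of the moduli to which $g$ preserves the standard line and the standard hyperplane, this gives
\[
f(g)\ll T^{n-1}Q^{(2n-3)/4}
\]
away from the cosets near a Weyl element.

\subsection{Amplification and counting}

An amplifier supported on primes of size $X$ leads us to count elements $\gamma\in D$ of bounded real size with a given value of $Q$. Their determinants and denominators are of little use to us. What matters is that \emph{all their minors} have a common denominator $Y\ll X^2$, where the exponent does not depend on $n$.

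Suppose that two such elements are close at the real place and act on the distinguished line by the same scalar modulo $Q$. Then the reduced norm of their difference is small, is divisible by $Q$, and has denominator at most $Y^2$. It must therefore vanish, and in a division algebra this means that the elements are equal. The pigeonhole principle now bounds their number by $Q+Y^{2n}/Q^{n-1}$. This is an arithmetic version of the Singleton bound for rank-metric codes \cite{Del}.

Combining the count with the decay of $f$ gives
\[
|\varphi(x)|^2\ll \frac{T^{2n-3}}{X}+X^{2n-1}T^{n-1},
\]
and it remains to balance the two terms.

\section{Non-archimedean newvectors}\label{sec:local}

In this section $p$ is any prime and $n\geq3$. We proceed as follows.
\begin{itemize}
\item Section~\ref{sec:groups} introduces the relevant compact groups and the translated newvector.
\item Section~\ref{sec:dim} bounds the dimension of the representation that this vector generates.
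\item Section~\ref{sec:vol} bounds the volumes of double cosets from below.
\item Section~\ref{sec:mainlocal} combines the two into Proposition~\ref{pr:local}, the statement that is used globally.
\end{itemize}

\subsection{Groups, measures and new-vector theory}\label{sec:groups}

We write matrices in the block form
\begin{equation}\label{eq:block}
g=\begin{pmatrix}A&u\\ v&d\end{pmatrix},
\end{equation}
where $A$ has size $n-1$, $u$ is a column and $v$ is a row. For $i,j\geq0$, let $K(i,j)$ be the group of $g\in\GL_n(\Z_p)$ with $u\equiv0\bmod p^i$ and $v\equiv 0\bmod p^j$. We normalise the Haar measure by $\vol K(0,0)=1$. For $j\geq1$ the index of $K(0,j)$ is $p^{(j-1)(n-1)}(p^n-1)/(p-1)$, so that
\begin{equation}\label{eq:index}
\vol(K(0,j))^{-1}\leq 2p^{j(n-1)}\qquad(j\geq0).
\end{equation}

Let $c\geq1$, and let $\pi$ be an irreducible unitary representation of $\GL_n(\Q_p)$ with trivial central character such that $\pi^{K(0,c)}$ is a line. Choose integers $m,e\geq0$ with $c=2m+e$, and set
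\[
H=K(m,m+e),\qquad J=K(0,e),\qquad s_m=\diag(p^m,\dots,p^m,1).
\]
Then $H\subseteq J$ and $H=s_mK(0,c)s_m^{-1}$. Thus $\pi^H$ is a line, and $H$ has the same volume as $K(0,c)$. We fix a unit vector $\xi\in\pi^H$.

Let $\tau$ be the representation of $J$ generated by $\xi$. It is finite-dimensional, and it is irreducible by an argument familiar from \cite{Mar,Sah}. Indeed, in a decomposition of $\tau$ into irreducibles, every component of $\xi$ is non-zero and $H$-invariant, so there is only one component.

\subsection{The dimension of the type}\label{sec:dim}

Write $R_k=\Z/p^k\Z$. The only external input here is a consequence of Onn's determination of the character degrees of automorphism groups of modules of rank two.

\begin{lemma}[{\cite[Theorem~1.4]{Onn}}]\label{lm:onn}
For any prime $p$ and any $m\geq1$, $e\geq0$, the irreducible complex representations of $\Aut(R_{m+e}\oplus R_m)$ have dimension at most $p^{m-1}(p+1)$.
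\end{lemma}

The Fourier transform in the next proof is the usual change of polarisation for the dual pair $(\GL_n,\GL_2)$.

\begin{prop}\label{pr:dim}
We have $\dim\tau\leq 2n^2(m+1)\,p^{m(2n-3)}$.
\end{prop}

\begin{proof}
If $m=0$, then $J=H$ and $\dim\tau=1$. Assume that $m\geq1$.

Let $\mathcal{X}$ be the set of primitive rows $x\in R_{m+e}^n$ with $x_k\equiv0\bmod p^e$ for $k<n$, and let $\mathcal{Y}$ be the set of all columns in $R_m^n$. The group $J$ acts on $\mathcal{X}\times\mathcal{Y}$ by $(x,y)\cdot g=(xg,g^{-1}y)$. The stabiliser of the point whose two entries are the last standard basis vector is contained in $H$, so it fixes $\xi$. By Frobenius reciprocity, $\tau$ embeds into the space of functions $\C[\mathcal{X}\times\mathcal{Y}]$.

For such a function $\Phi$ and a row $w\in R_m^n$, put
\[
\widehat\Phi(x,w)=\sum_{y\in\mathcal{Y}}\Phi(x,y)\exp(2\pi i\,wy/p^m).
\]
The transform of $(x,y)\mapsto\Phi(xg,g^{-1}y)$ is $(x,w)\mapsto\widehat\Phi(xg,wg)$. Hence $\tau$ embeds into the functions on pairs of rows $(x,w)$, with $J$ acting on both rows by right multiplication.

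Put $M=R_{m+e}\oplus R_m$, and view $(x,w)$ as the row $z\in M^n$ with $z_k=(x_k,w_k)$. This row lies in
\[
\Zc=\{z\in M^n: p^mz_k=0\text{ for }k<n,\text{ and some $z_k$ has order }p^{m+e}\}.
\]
The set $\Zc$ is stable under $J$: the first condition is preserved because $v\equiv0\bmod p^e$ in \eqref{eq:block}, and the second depends only on the subgroup generated by the $z_k$. It also carries a commuting action of $\mathcal{A}=\Aut(M)$. Decomposing $\C[\Zc]$ under $\mathcal{A}$, we see that $\tau$ embeds into $\Hom_{\mathcal{A}}(\rho,\C[\Zc])$ for some irreducible representation $\rho$ of $\mathcal{A}$. The functions on a single orbit contain $\rho$ at most $\dim\rho$ times. By Lemma~\ref{lm:onn},
\begin{equation}\label{eq:dimorb}
\dim\tau\leq 2p^m\cdot\#(\mathcal{A}\backslash\Zc).
\end{equation}

To count orbits, we bring $z\in\Zc$ into a normal form. Choose $k$ such that $z_k$ has order $p^{m+e}$; if $e\geq1$, then necessarily $k=n$. Since $\mathcal{A}$ is transitive on the elements of this order, we may assume that $z_k=(1,0)$. For $i\neq k$ we have $z_i=(x_i,w_i)$ with $x_i\in p^eR_{m+e}$, a set of $p^m$ elements.

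Let $p^r$ be the largest order among the $w_i$, and let it be attained at $l\neq k$. The automorphisms
\[
(a,b)\mapsto(a+p^esb,\,tb),\qquad s\in R_m,\quad t\in R_m^\times,
\]
fix $(1,0)$ and do not change the orders of the $w_i$. Using $t$, we arrange that $w_l=p^{m-r}$. Using $s$, we then reduce $x_l$ modulo $p^{e+m-r}$, which leaves $p^{m-r}$ values. Each of the other $n-2$ entries has at most $p^{m+r}$ values. Since $n\geq3$, we obtain
\[
\#(\mathcal{A}\backslash\Zc)\leq n^2\sum_{r=0}^mp^{m(n-1)+r(n-3)}\leq n^2(m+1)p^{m(2n-4)}.
\]
Inserting this into \eqref{eq:dimorb} finishes the proof.
\end{proof}

\subsection{A volume estimate}\label{sec:vol}

For $g\in J$ as in \eqref{eq:block}, define
\begin{equation}\label{eq:ij}
i(g)=\min(m,\ord_pu),\qquad j(g)=\min(m+e,\ord_pv),\qquad q(g)=p^{i(g)+j(g)}.
\end{equation}
Here the valuation of a vector is the least valuation of its entries. Thus $q(g)$ divides $p^c$, with equality exactly when $g\in H$. We also put
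\[
E=p^m\ \text{ if } e=0,\qquad E=1\ \text{ if } e\geq1.
\]

\begin{lemma}\label{lm:orbit}
Let $r\geq2$ and $a,b\geq0$. Let $u_0$ be a primitive column and $v_0$ a primitive row in $\Z_p^r$. As $k$ runs over $\GL_r(\Z_p)$, the pair $(v_0k\bmod p^b,\ k^{-1}u_0\bmod p^a)$ takes at least $\frac14p^{r(a+b)-\min(a,b)}$ values.
\end{lemma}

\begin{proof}
The inverse transpose exchanges the two entries, so we may assume that $b\geq a$. The first entry runs over all primitive rows modulo $p^b$, of which there are at least $\frac12p^{rb}$.

We may take $v_0=(0,\dots,0,1)$. Write $u_0=(u_1,u_2)$ with $u_1\in\Z_p^{r-1}$ and $u_2\in\Z_p$. The stabiliser of $v_0$ acts by $u_1\mapsto Bu_1+u_2y$, with arbitrary $B\in\GL_{r-1}(\Z_p)$ and $y\in\Z_p^{r-1}$. Either $u_2$ is a unit or $u_1$ is primitive. In both cases the orbit of $u_1$ contains all primitive vectors, and these give at least $\frac12p^{(r-1)a}$ classes modulo $p^a$.
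\end{proof}

\begin{prop}\label{pr:vol}
For $g\in J$ we have
\[
\frac{\vol(HgH)}{\vol(H)}\geq\frac1{4E}\Big(\frac{p^c}{q(g)}\Big)^{n-\frac32}.
\]
\end{prop}

\begin{proof}
For $m=0$ we have $g\in H$ and there is nothing to prove, so let $m\geq1$. Put $a=m-i(g)$ and $b=m+e-j(g)$, so that $p^{a+b}=p^c/q(g)$.

Attach to $g$ its last row $x=(v,d)$ modulo $p^{m+e}$, and the last column $y=(u',d')$ of $g^{-1}$ modulo $p^m$. Since every $K(i,0)$ is a group, we have $\min(m,\ord_pu')=i(g)$. Multiplying $g$ on the left by an element of $H$ replaces $(x,y)$ by $(tx,t^{-1}y)$, where $t\in R_{m+e}^\times$ is the lower right entry of that element.

Multiplying $g$ on the right by $\diag(k,1)\in H$, with $k\in\GL_{n-1}(\Z_p)$, fixes $d$ and $d'$ and replaces $(v,u')$ by $(vk,k^{-1}u')$. By Lemma~\ref{lm:orbit}, this produces at least
\[
\tfrac14p^{(n-1)(a+b)-\min(a,b)}\geq\tfrac14p^{(n-3/2)(a+b)}
\]
different pairs $(x,y)$.

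Two of these pairs can belong to the same coset in $H\backslash J$ only if they differ by a scalar $t$ with $td\equiv d\bmod p^{m+e}$. If $e\geq1$, then $d$ is a unit and so $t=1$. If $e=0$, there are at most $p^m$ scalars altogether. Each coset therefore accounts for at most $E$ pairs.
\end{proof}

\begin{rem}\label{rem:weyl}
The factor $E$ comes from the cosets on which $d$ is not a unit, such as that of the long Weyl element. For $n=2$ the same element obstructs the volume bounds of \cite{AT}, where it is excluded by shrinking the support of the test function. Choosing $e\geq1$ has that effect here, at the price of a bounded power of $p$.
\end{rem}

\subsection{The main local estimates}\label{sec:mainlocal}

Define
\[
\kappa_p=\frac{\dim\tau}{\vol(J)},\qquad f_p(g)=\kappa_p\,\langle\xi,\pi(g)\xi\rangle\cdot\mathbf{1}_J(g).
\]
For any function $f$ on a group we write $f^*(g)=\overline{f(g^{-1})}$.

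\begin{prop}\label{pr:local}
The function $f_p$ has the following properties.
\begin{enumerate}
\item We have $f_p*f_p^*=f_p$ and $\pi(f_p)\xi=\xi$.
\item We have $|f_p|\leq\kappa_p\leq4n^2(m+1)\,p^{c(n-1)-m}$.
\item For $g\in J$ we have $|f_p(g)|^2\leq 8E\kappa_p\,p^{c(n-1)}\big(q(g)/p^c\big)^{n-3/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
As $\tau$ is irreducible, the Schur orthogonality relations give the first statement, together with $\|f_p\|_2^2=\kappa_p$. The second statement follows from Proposition~\ref{pr:dim} and \eqref{eq:index}. Finally, $f_p$ is bi-$H$-invariant, so that
\[
|f_p(g)|^2\vol(HgH)\leq\|f_p\|_2^2=\kappa_p .
\]
Proposition~\ref{pr:vol} and \eqref{eq:index} now give the third statement.
\end{proof}

\section{Global framework}\label{sec:global}

We now fix the adelic notation. In this section and the next, $D$ may be any central simple algebra of degree $n\geq3$ over $\Q$ that splits over $\R$, including $\Mat_n(\Q)$.

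\subsection{Adelic groups and measures}

Let $G$ be the quotient of the algebraic group $D^\times$ by its centre, and write $\nr$ for the reduced norm. For a prime $q$, let $K_q$ be the image of $\Oc_q^\times$ in $G_q=G(\Q_q)$. Put
\[
K_\infty=\PO(n),\qquad K_\fin=\prod_qK_q,\qquad K^N=\prod_{q\nmid N}K_q .
\]
We give each $K_q$ volume one, and we scale the measure at infinity so that $[G]=G(\Q)\backslash G(\A)$ has volume one. The right regular representation on $L^2([G])$ is denoted by $R$. When $D$ is a division algebra, $[G]$ is compact.

By strong approximation, functions on $\mathbb{X}_N$ correspond to functions on $[G]$ that are right invariant under $K_\infty$ and under the local unit groups of $\Oc_0(N)$. This correspondence preserves both norms.

\subsection{The translated newform}

Let $\varphi$ be a newform of level $N$ with $\|\varphi\|_2=1$, generating $\pi=\bigotimes_v\pi_v$. For each $p\mid N$ we choose a decomposition $\ord_pN=2m_p+e_p$ and apply Section~\ref{sec:local} to $\pi_p$. Two choices will occur:
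\begin{itemize}
\item[(I)] $N$ is arbitrary and every $e_p$ lies in $\{0,1\}$, so that $\prod_pp^{m_p}=N_0$;
\item[(II)] $N=p^c>1$ and $e_p\in\{1,2\}$, so that $p^{m_p}\geq N^{1/2}/p$ and $E=1$.
\end{itemize}
In either case we put
\begin{equation}\label{eq:shift}
\varphi'=R\big((s_{m_p})_{p\mid N}\big)\varphi .
\end{equation}
Then $\|\varphi'\|_\infty=\|\varphi\|_\infty$, and the component of $\varphi'$ at $p\mid N$ is a multiple of the vector $\xi$.

\section{The pretrace inequality I}\label{sec:pre1}

This section reduces the size of $\varphi'$ to a sum over rational points. Estimating that sum without any arithmetic input gives the local bound.

\subsection{The test function}

At the real place, let $f_\infty\geq0$ be a smooth bi-$K_\infty$-invariant function of integral one. If $\lambda$ is the Laplace eigenvalue of $\varphi$, then $\|R(g)\varphi'-\varphi'\|_2$ is $O(\sqrt\lambda)$ times the distance from $gK_\infty$ to $K_\infty$. Moreover, $\pi_\infty^{K_\infty}$ is a line. Taking the support of $f_\infty$ close to $K_\infty$, we can therefore arrange that $R(f_\infty)$ multiplies $\varphi'$ by a scalar of modulus at least $1/2$. The choice depends only on an upper bound for $\lambda$. We write $U$ for the support of $f_\infty*f_\infty^*$.

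At the primes dividing $N$ we take $f_N=\prod_{p\mid N}f_p$. Here $f_p$ is viewed as a function on $G_p$ supported on the image of the corresponding group $J_p$. For $g$ in the support of $f_N$, we call
\[
\bi=\big(i(g_p),j(g_p)\big)_{p\mid N}
\]
the \emph{profile} of $g$, and we put $Q=Q(\bi)=\prod_{p\mid N}q(g_p)$. The number of profiles is $O(N^\eps)$.

\begin{lemma}\label{lm:fN}
Let $g$ lie in the support of $f_N$ and have profile $\bi$. With the choices {\rm(I)} and {\rm(II)}, respectively, we have
\begin{align}
f_N(g)&\ll\frac{N^{n-1+\eps}}{N_0}\min\Big(1,\ Q^{\frac{2n-3}4}N^{-\frac{2n-5}4}\Big),\label{eq:fI}\\
f_N(g)&\ll_p N^\eps\min\Big(N^{n-\frac32},\ N^{\frac{n-1}2}Q^{\frac{2n-3}4}\Big).\label{eq:fII}
\end{align}
\end{lemma}

\begin{proof}
We multiply the bounds of Proposition~\ref{pr:local} over $p\mid N$. The constants and the factors $m_p+1$ contribute $O(N^\eps)$.

With (I), we have $\prod_p\kappa_p\ll N^{n-1+\eps}/N_0$, and the product of the factors $E$ is at most $N_0$. Hence
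\[
|f_N(g)|^2\ll N^\eps\Big(\frac{N^{n-1}}{N_0}\Big)^2N_0^2\Big(\frac QN\Big)^{n-\frac32},
\]
and \eqref{eq:fI} follows from $N_0^2\leq N$. With (II), we have $\kappa_p\ll_pN^{n-3/2+\eps}$ and $E=1$, so that $|f_N(g)|^2\ll_pN^{n-1+\eps}Q^{n-3/2}$.
\end{proof}

At the remaining places, we allow any compactly supported bi-$K^N$-invariant function $\alpha$ on $\prod'_{q\nmid N}G_q$. When a function on some of the places is evaluated at an element of $G(\A)$, the projection to those places is understood.

\begin{prop}\label{pr:pretrace}
Suppose that $R(\alpha)\varphi'=\Lambda\varphi'$, and put $\beta=\alpha*\alpha^*$. For $x\in G(\A)$ we have
\[
|\Lambda|^2|\varphi'(x)|^2\ll\sum_{\substack{\gamma\in G(\Q)\\ x_\infty^{-1}\gamma x_\infty\in U}}|f_N(x^{-1}\gamma x)|\cdot|\beta(x^{-1}\gamma x)|.
\]
\end{prop}

\begin{proof}
Let $F=f_\infty\otimes f_N\otimes\alpha$ and $k(x,y)=\sum_{\gamma\in G(\Q)}F(x^{-1}\gamma y)$. By Proposition~\ref{pr:local}, $R(F)$ multiplies $\varphi'$ by a scalar of modulus at least $|\Lambda|/2$. The Cauchy--Schwarz inequality and unfolding give
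\[
|R(F)\varphi'(x)|^2\leq\int_{[G]}|k(x,y)|^2\,dy=\sum_{\gamma\in G(\Q)}(F*F^*)(x^{-1}\gamma x).
\]
It remains to use that $f_N*f_N^*=f_N$ and that $f_\infty*f_\infty^*$ is bounded.
\end{proof}

\subsection{The local bound}

Let $\Omega\subset G(\A)$ be compact. For $x\in\Omega$ and any finite adelic point $g$, we have
\begin{equation}\label{eq:finite}
\#\{\gamma\in G(\Q):x^{-1}\gamma x\in U\times gK_\fin\}\ll_\Omega1.
\end{equation}
Indeed, if $\gamma_1$ and $\gamma_2$ lie in this set, then $\gamma_1^{-1}\gamma_2$ belongs to the finite set $G(\Q)\cap\Omega(U^{-1}U\times K_\fin)\Omega^{-1}$.

\begin{theorem}[Local bound]\label{th:local}
Let $D$ be a central simple algebra of degree $n\geq3$ over $\Q$ that splits over $\R$. Let $\varphi$ be an $L^2$-normalised newform of level $N$, and define $\varphi'$ by \eqref{eq:shift} with the choice {\rm(I)}. For every compact set $\Omega\subset G(\A)$ we have
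\[
\|\varphi'|_\Omega\|_\infty\ll_\Omega N^\eps\Big(\frac{N^{n-1}}{N_0}\Big)^{1/2}.
\]
\end{theorem}

\begin{proof}
Apply Proposition~\ref{pr:pretrace} with $\alpha=\mathbf{1}_{K^N}$. By \eqref{eq:finite} the sum has $O_\Omega(1)$ non-zero terms, and each of them is bounded by \eqref{eq:fI}.
\end{proof}

\section{Amplification and counting}\label{sec:amp}

From now on $D$ is a division algebra, and $x$ lies in a fixed compact set that surjects onto $[G]$. We first choose the function $\alpha$. We then count the rational points that it brings into Proposition~\ref{pr:pretrace}. The outcome is collected in Corollary~\ref{cor:count}.

\subsection{Hecke operators and the amplifier}

Let $\ell\nmid N$ be a prime at which $D$ splits. An element $g\in\GL_n(\Q_\ell)$ has \emph{type} $\mu=(\mu_1\geq\dots\geq\mu_n)$ if it lies in the double coset of $\diag(\ell^{\mu_1},\dots,\ell^{\mu_n})$ under $\GL_n(\Z_\ell)$. This double coset has volume at least $\ell^{2|\mu|}$, where
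\[
|\mu|=\frac12\sum_{i<j}(\mu_i-\mu_j).
\]
We define the \emph{height} of $g$ by
\[
h_\ell(g)=\ell^{\sum_i\max(0,-\mu_i)}.
\]
It is the least power of $\ell$ that clears the denominators of all minors of $g$, where we count $1$ as the empty minor. By the Cauchy--Binet formula, and by the expansion of the determinant of a sum in complementary minors,
\begin{equation}\label{eq:height}
h_\ell(gg')\leq h_\ell(g)h_\ell(g'),\qquad h_\ell(g)h_\ell(g')\det(g-g')\in\Z_\ell .
\end{equation}

On $G_\ell$, let $T_\ell$ be $\ell^{-(n-1)/2}$ times the indicator function of the type $(1,0,\dots,0)$. Let $S_\ell$ be $\ell^{-(n-1)}$ times the indicator function of the type $(1,0,\dots,0,-1)$. Two lattices in the latter relative position have exactly one common sublattice of index $\ell$, and a lattice has $(\ell^n-1)/(\ell-1)$ sublattices of index $\ell$. This gives the Hecke relation
\begin{equation}\label{eq:hecke}
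T_\ell*T_\ell^*=S_\ell+\theta_\ell\mathbf{1}_{K_\ell},\qquad\theta_\ell=1+\ell^{-1}+\dots+\ell^{-(n-1)}.
\end{equation}
We use it for Iwaniec's trick, as is done for $n=3$ in \cite{HRR}.

The Satake transform of $T_\ell$ is the sum of the $n$ Satake parameters, and the spherical Plancherel measure is a probability measure on the tempered parameters \cite{Mac}. Together with \eqref{eq:hecke}, this shows that
\begin{equation}\label{eq:L2}
\|T_\ell\|_2,\quad\|S_\ell\|_2,\quad\|T_\ell*T_\ell^*\|_2,\quad\|S_\ell*S_\ell^*\|_2\ \ll 1 .
\end{equation}

\begin{lemma}\label{lm:amp}
Let $N$ be large and $X\geq N^{1/40}$. There is a function $\alpha$ with $R(\alpha)\varphi'=\Lambda\varphi'$ and $\Lambda\gg X/\log X$, such that $\beta=\alpha*\alpha^*$ has the following properties.
\begin{enumerate}
\item We have $|\beta(1)|\leq\|\beta\|_2\ll X$.
\item Every $g\notin K^N$ in the support of $\beta$ has a representative $(g_q)$ with $g_q\in\Oc_q^\times$ outside one or two primes $\ell\in[X,2X]$. At these primes the entries of its type lie in $[-2,2]$, and $\prod_\ell|\det g_\ell|_\ell\in[\frac12,2]$.
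\item Put $h(g)=\prod_\ell h_\ell(g_\ell)$ for this representative. Then either
\[
h(g)\leq2X\ \text{ and }\ \beta(g)\ll X^{-2},\qquad\text{or}\qquad h(g)\leq4X^2\ \text{ and }\ \beta(g)\ll X^{-3}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $T_\ell$ acts on $\varphi'$ by $\nu$, then $S_\ell$ acts by $|\nu|^2-\theta_\ell$. Since $\theta_\ell\geq1$, one of these two eigenvalues has modulus at least $1/2$. Hence there is a set $\Pc$ of $\gg X/\log X$ primes $\ell\in[X,2X]$ as above, on which the same one of the two operators has an eigenvalue $\nu_\ell$ with $|\nu_\ell|\geq1/2$. Call this operator $V_\ell$, extend it by $\mathbf{1}_{K_q}$ at all other primes $q\nmid N$, and put
\[
\alpha=\sum_{\ell\in\Pc}\nu_\ell^{-1}V_\ell .
\]
Then $\Lambda=\#\Pc$ and
\[
\beta=\sum_{\ell\neq\ell'}\frac{V_\ell\otimes V_{\ell'}^*}{\nu_\ell\overline{\nu_{\ell'}}}+\sum_\ell\frac{V_\ell*V_\ell^*}{|\nu_\ell|^2}.
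\]
Each $g\notin K^N$ lies in the support of at most two of these terms, and $K^N$ meets only those of the second sum. By \eqref{eq:L2}, both sums have $L^2$-norm $O(X)$. This proves the first claim.

For the other claims we go through the terms.
\begin{itemize}
\item The term $T_\ell\otimes T_{\ell'}^*$ is supported on the types $(1,0,\dots,0)$ at $\ell$ and $(0,\dots,0,-1)$ at $\ell'$. The height is $\ell'$ and the value is $O(X^{-(n-1)})$.
\item Outside $K_\ell$, the term $T_\ell*T_\ell^*$ equals $S_\ell$. The height is $\ell$ and the value is $O(X^{-(n-1)})$.
\item On the support of $S_\ell\otimes S_{\ell'}^*$, the height is $\ell\ell'$ and the value is $O(X^{-2(n-1)})$.
\item By \eqref{eq:height}, the term $S_\ell*S_\ell^*$ is supported on types $\mu$ with $\sum_i\mu_i=0$ and height at most $\ell^2$. By \eqref{eq:L2} and bi-invariance, its value there is $O(\ell^{-|\mu|})$. If the height is $\ell$, then $|\mu|=n-1$. If it is $\ell^2$, then the non-zero entries of $\mu$ are $(2,-2)$, $(2,-1,-1)$, $(1,1,-2)$ or $(1,1,-1,-1)$. The corresponding values of $|\mu|$ are $2n-2$, $2n-3$, $2n-3$ and $2n-4$. The last type requires $n\geq4$, so $|\mu|\geq3$ in all four cases.
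\end{itemize}
As $n\geq3$, the claims hold for every term.
\end{proof}

\subsection{Analysing the support condition}

Consider an element $\gamma\in G(\Q)$ that contributes to Proposition~\ref{pr:pretrace} with this amplifier, and suppose that the part of $x^{-1}\gamma x$ away from $N\infty$ is not in $K^N$. We can scale a lift of $\gamma$ to $D^\times$ by a rational number, so as to achieve two things: $x_p^{-1}\gamma x_p\in J_p$ for $p\mid N$, and at the other primes $x^{-1}\gamma x$ is a representative as in Lemma~\ref{lm:amp}.

Fix one such lift for each $\gamma$, and write $h(\gamma)$ for the height of this representative. Let $\Sc(\bi)\subset D^\times$ be the set of lifts for which $x^{-1}\gamma x$ has profile $\bi$.

The product formula gives $|\nr\gamma|\in[\frac12,2]$ for these lifts. Hence
\begin{equation}\label{eq:compact}
x_\infty^{-1}\gamma x_\infty\in\mathcal{C}\qquad(\gamma\in\Sc(\bi))
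\end{equation}
for a fixed compact set $\mathcal{C}\subset\GL_n(\R)$. Finally, let $d(\gamma)\in\Z/Q\Z$ be the class that agrees, at each $p\mid N$, with the lower right entry of $x_p^{-1}\gamma x_p$.

\begin{lemma}\label{lm:norms}
Let $\gamma,\gamma'\in\Sc(\bi)$, and put $h=h(\gamma)h(\gamma')$.
\begin{enumerate}
\item If $Q'\mid Q$ and $d(\gamma)\equiv d(\gamma')\bmod Q'$, then $h\cdot\nr(\gamma-\gamma')\in Q'\Z$.
\item We have $h^2\cdot\nr(\gamma\gamma'-\gamma'\gamma)\in Q\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reduced norm is invariant under conjugation, so we may check both statements prime by prime after conjugating by $x$. At the primes not dividing $N$, they follow from \eqref{eq:height} and from the integrality of $\nr$ on $\Oc_q$.

Let $p\mid N$, and let $(i,j)$ be the entry of $\bi$ at $p$. The integral matrices \eqref{eq:block} with $p^i\mid u$ and $p^j\mid v$ form a ring, on which $g\mapsto d\bmod p^{i+j}$ is a ring homomorphism. On this ring,
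\[
\det g=d\det A-v\operatorname{adj}(A)u\equiv d\det A\pmod{p^{i+j}}.
\]
The first statement is now immediate. The second follows because a commutator has $d\equiv0\bmod p^{i+j}$.
\end{proof}

\subsection{Counting results}

Our main counting result uses differences of elements, and it applies for all sizes of $Q$.

\begin{lemma}\label{lm:singleton}
For $Y\geq1$ and any divisor $Q'$ of $Q$, we have
\[
\#\{\gamma\in\Sc(\bi):h(\gamma)\leq Y\}\ll Q'+\frac{Y^{2n}}{(Q')^{n-1}}.
\]
\end{lemma}

\begin{proof}
Define $\eta>0$ by $2\,n!\,\eta^n=Q'/Y^2$. We cover $\mathcal{C}\subset\R^{n^2}$ by $O(1+(Y^2/Q')^n)$ cubes of side $\eta$. We sort the elements $\gamma$ by a cube containing $x_\infty^{-1}\gamma x_\infty$ and by the class of $d(\gamma)$ modulo $Q'$.

If $\gamma$ and $\gamma'$ fall into the same class, then
\[
h(\gamma)h(\gamma')\,|\nr(\gamma-\gamma')|\leq Y^2\,n!\,\eta^n<Q'.
\]
By Lemma~\ref{lm:norms} we get $\nr(\gamma-\gamma')=0$. Since $D$ is a division algebra, this forces $\gamma=\gamma'$. The number of elements is therefore at most the number of classes.
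\end{proof}

When $Q$ is very large and has no divisor of a convenient size, we use commutators instead. This device, and the count inside a field that follows it, are taken from Toma \cite{Tom1}, who builds on \cite{SV,Tem}. Measuring denominators by the height $h$ makes the threshold a fixed power of $X$.

\begin{lemma}\label{lm:field}
There is a constant $C_0$ such that $\#\Sc(\bi)\ll X^2$ whenever $Q>C_0X^8$.
\end{lemma}

\begin{proof}
For $\gamma,\gamma'\in\Sc(\bi)$, we have $\nr(\gamma\gamma'-\gamma'\gamma)\ll1$ by \eqref{eq:compact}, and $h(\gamma)^2h(\gamma')^2\leq 256X^8$. If $C_0$ is large, Lemma~\ref{lm:norms} shows that this norm vanishes, so $\gamma$ and $\gamma'$ commute. Thus $\Sc(\bi)$ lies in a subfield $L\subset D$, of degree at most $n$.

Each $\gamma\in\Sc(\bi)$ is a unit of $L$ away from at most two rational primes $\ell\in[X,2X]$. At these primes both $\ell^2\gamma$ and $\ell^2\gamma^{-1}$ are integral. The elements of $\Sc(\bi)$ therefore generate only $O(X^2)$ fractional ideals of $L$.

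If two elements generate the same ideal, their quotient is an algebraic integer. Its conjugates are eigenvalues of a matrix in $\mathcal{C}\mathcal{C}^{-1}$, so they are bounded. This leaves $O(1)$ minimal polynomials, each with at most $n$ roots in $L$.
\end{proof}

We now attach the weights of the amplifier, and set
\[
W(\bi)=\sum_{\gamma\in\Sc(\bi)}|\beta(x^{-1}\gamma x)|.
\]

\begin{cor}\label{cor:count}
The following bounds hold.
\begin{enumerate}
\item For every profile, $W(\bi)\ll X\big(Q^{1/2}+X^{2n}Q^{-(n-1)/2}\big)$.
\item If $Q>C_0X^8$, then $W(\bi)\ll1$.
\item If $N=p^c$ and $Q>X^4$, then $W(\bi)\ll_pX$.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{eq:finite} and Lemma~\ref{lm:amp},
\[
\sum_{\gamma\in\Sc(\bi)}|\beta(x^{-1}\gamma x)|^2\ll\|\beta\|_2^2\ll X^2 .
\]
The first bound follows from the Cauchy--Schwarz inequality and Lemma~\ref{lm:singleton} with $Y=4X^2$ and $Q'=Q$.

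The second bound follows from Lemma~\ref{lm:field}, because every weight is $O(X^{-2})$.

In the third case, $Q$ has a divisor in $(X^2/p,X^2]$ and a divisor in $(X^4/p,X^4]$. By Lemma~\ref{lm:singleton}, there are $O_p(X^2)$ elements of height at most $2X$, and $O_p(X^4)$ elements of height at most $4X^2$. Part 3 of Lemma~\ref{lm:amp} then gives $W(\bi)\ll_pX^{-2}\cdot X^2+X^{-3}\cdot X^4\ll X$.
\end{proof}

\section{The pretrace inequality II}\label{sec:pre2}

We now insert the amplifier into the pretrace inequality and draw two conclusions from it:
\begin{itemize}
\item In Section~\ref{sec:gen} we use the choice (I), which is uniform in the level, and obtain Theorem~\ref{th:general}.
\item In Section~\ref{sec:dep} we use the choice (II). It removes the factor $E$ and provides divisors of $Q$ of every size, and this gives Theorem~\ref{th:depth}.
\end{itemize}
We may assume that $N$ is large, since bounded levels are covered by Theorem~\ref{th:local}.

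\subsection{An amplified pretrace inequality}

For a profile $\bi$, let $\|f_N\|_\bi$ denote the supremum of $|f_N|$ over the elements of that profile.

\begin{prop}\label{pr:amplified}
For $N^{1/40}\leq X\leq N$ we have
\[
|\varphi'(x)|^2\ll\frac{N^\eps}{X^2}\Big(X\|f_N\|_\infty+\max_\bi W(\bi)\,\|f_N\|_\bi\Big).
\]
\end{prop}

\begin{proof}
Apply Proposition~\ref{pr:pretrace} with the function $\alpha$ from Lemma~\ref{lm:amp}, so that $|\Lambda|^2\gg X^2N^{-\eps}$. By \eqref{eq:finite}, there are $O(1)$ terms with $x^{-1}\gamma x\in U\times K_\fin$, and each is at most $|\beta(1)|\cdot\|f_N\|_\infty\ll X\|f_N\|_\infty$. Every other term belongs to one of the $O(N^\eps)$ sets $\Sc(\bi)$.
\end{proof}

\subsection{The general bound}\label{sec:gen}

\begin{proof}[Proof of Theorem~\ref{th:general}]
We make the choice (I) and write $B=N^{n-1+\eps}/N_0$, so that $\|f_N\|_\infty\ll B$ by \eqref{eq:fI}.

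If $Q>C_0X^8$, then part 2 of Corollary~\ref{cor:count} gives $W(\bi)\|f_N\|_\bi\ll B$. If $Q\leq C_0X^8$, then part 1 of the corollary and \eqref{eq:fI} give
\[
W(\bi)\|f_N\|_\bi\ll BX\Big(Q^{\frac{2n-1}4}+X^{2n}Q^{-\frac14}\Big)N^{-\frac{2n-5}4}\ll BX^{4n-1}N^{-\frac{2n-5}4}.
\]
Proposition~\ref{pr:amplified} now yields
\[
|\varphi'(x)|^2\ll\frac{N^{n-1+\eps}}{N_0X}\Big(1+X^{4n-2}N^{-\frac{2n-5}4}\Big).
\]
We take $X=N^{2\delta_n}$, which lies in the permitted range and makes the bracket equal to $2$. Since $\|\varphi\|_\infty=\|\varphi'\|_\infty$, the theorem follows on taking square roots.
\end{proof}

\subsection{The depth aspect}\label{sec:dep}

\begin{proof}[Proof of Theorem~\ref{th:depth}]
We make the choice (II), so that $\|f_N\|_\infty\ll_pN^{n-3/2+\eps}$ by \eqref{eq:fII}.

If $Q>X^4$, then part 3 of Corollary~\ref{cor:count} gives $W(\bi)\|f_N\|_\bi\ll_pXN^{n-3/2+\eps}$. If $Q\leq X^4$, the second term dominates in part 1 of the corollary, and \eqref{eq:fII} gives
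\[
W(\bi)\|f_N\|_\bi\ll_pX^{2n+1}Q^{-\frac{n-1}2}\cdot N^{\frac{n-1}2+\eps}Q^{\frac{2n-3}4}\leq X^{2n+1}N^{\frac{n-1}2+\eps}.
\]
Proposition~\ref{pr:amplified} now yields
\[
|\varphi'(x)|^2\ll_pN^\eps\Big(\frac{N^{n-\frac32}}X+X^{2n-1}N^{\frac{n-1}2}\Big).
\]
The two terms agree for $X=N^{(n-2)/(4n)}$, which again lies in the permitted range. With this choice,
\[
\|\varphi\|_\infty^2=\|\varphi'\|_\infty^2\ll_pN^{n-\frac32-\frac{n-2}{4n}+\eps},
\]
as required.
\end{proof}

\end{document}
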